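# Edge-disjoint cycles with the same vertex set: a tight bound for a problem of Erdős

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1975 Erdős asked how many edges an $n$-vertex graph can have without containing two edge-disjoint cycles with the same vertex set. We prove that the answer is $\Theta(n\log\log n)$, and that the same holds for any fixed number $k\ge2$ of cycles. The best previous upper bound was $n(\log n)^{O(1)}$. The main step shows that regular bipartite sublinear expanders of large constant degree are Hamiltonian once their girth is at least $C\log\log n$.

## 1. Introduction

Erdős [11] asked three questions about pairs of edge-disjoint cycles. In the first, the vertex sets must be nested, and Bollobás [3] showed that $O(n)$ edges suffice. In the second, the cyclic orders must also agree. For $k$ such cycles, Draganić [8] proved the bound $n2^{O_k(\log^*n)}$, and Ai, Gutin and Hao [1] proved a linear bound.

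In the third question, the vertex sets must be equal. Let $f_k(n)$ be the maximum number of edges in an $n$-vertex graph without $k$ pairwise edge-disjoint cycles on the same vertex set. Two such cycles form a 4-regular graph. The graphs without 4-regular subgraphs constructed by Pyber, Rödl and Szemerédi [18] therefore give
$$f_k(n)=\Omega(n\log\log n)\qquad(k\ge2).$$
Chakraborti, Janzer, Methuku and Montgomery [5] improved the upper bound from $n^{3/2+o(1)}$ to $n(\log n)^{O(1)}$. We close the remaining gap.

**Theorem 1.** For every fixed $k\ge2$, we have $f_k(n)=\Theta(n\log\log n)$.

In particular, $O_k(n\log\log n)$ edges force a cycle with at least $k$ times as many chords as vertices. For $k=1$ this concerns a problem of Chen, Erdős and Staton [7]. There the bound $O(n\log^8n)$ was proved in [9], and a bound of essentially $n\log\log n$, due to Draganić and Girão, is announced in [8].

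Our main tool is a new Hamiltonicity theorem. Write $\partial U$ for the set of edges with exactly one end in $U$.

**Theorem 2.** There is $d_0$ such that for every $d\ge d_0$ and $a>0$ there is $C$ with the following property. Let $G$ be a $d$-regular bipartite graph on $n\ge C$ vertices with girth at least $C\log\log n$. If $|\partial U|\ge |U|/(\log n)^a$ whenever $|U|\le n/2$, then $G$ is Hamiltonian.

Earlier Hamiltonicity theorems for expanders have no girth assumption. They instead require expansion by a large constant factor [10], or polylogarithmic degree [4, 17]. The latter is unavailable at density $\log\log n$.

**Outline.** Section 2 finds a regular subgraph of constant degree and large girth. Sections 3 and 4 find inside it an *exactly regular* sublinear expander, by maximising an entropy, and split this expander into $k$ spanning regular expanders. Sections 5–7 prove that each of these is Hamiltonian. For that, we build a cycle which can absorb other cycles at certain marked edges. We then cover the remaining vertices by cycles that each contain a marked edge.

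**Borrowed ideas.** Combining strong local expansion with weak global expansion is the theme of [8]; here the local expansion comes from girth. Section 2 adapts the degree classes and random sampling of Janzer and Sudakov [13], and obtains girth by sparsification as in Kun [15]. The size penalty in Section 4 goes back to Komlós and Szemerédi [14]. The zigzag absorber is a standard gadget, versions of which appear in [4, 5]. Conditioned random walks are used to connect vertices in [4].

Throughout, $\log$ has base 2 and $n$ is sufficiently large.

## 2. A regular subgraph of large girth

We use two known results.

**Theorem A** [13, Theorem 1.2]. For every $K$ there is $C_K$ such that every graph with maximum degree at most $\Delta$, where $\Delta\ge4$, and average degree at least $C_K\log\log\Delta$ has a $K$-regular subgraph.

**Theorem B** [6, 13]. For every $q$ there is $c_q>0$ such that the following holds for all large $r$. Every $K_{q,q}$-free graph with maximum degree at most $\Delta$, where $\Delta\geq 4$, and average degree at least $80r^2\log\log\Delta$ has a regular subgraph of degree at least $c_qr/\log r$.

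Indeed, [13, Theorem 5.3] gives a subgraph of average degree at least $r/(160(q+1)\log r)$ whose degrees are within a factor 64 of each other. By [6], such a graph has a regular subgraph whose degree is smaller by at most an absolute constant factor.

Put $\varphi(x)=2^{(\log\log x)^3}$.

**Proposition 3.** For all $K,q\ge2$ there is $C$ with the following property. Every $K_{q,q}$-free $n$-vertex graph of average degree at least $C\log\log n$ contains, for some $N\ge\varphi(\varphi(n))$, a $K$-regular bipartite subgraph with at most $N$ vertices and girth at least $(\log\log N)^2$.

*Proof.* Choose $r$ large in terms of $K$, and then $C$ large in terms of $q$ and $r$. Pass to a bipartite subgraph with sides $|A|\ge|B|$ in which every vertex of $A$ has degree exactly $D=\lfloor C\log\log n/4\rfloor$.

**Case 1: at least half of the edges meet vertices of $B$ of degree at most $\varphi(n)$.**

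Put $n_0=n$ and $n_{i+1}=\varphi(n_i)$. Since $\log\log n_1=3\log\log\log n$, Theorem B gives a regular subgraph $G_0$ of degree $D_0\ge(\log\log n)^{1/5}$. If $G_i$ has a subgraph with at most $n_{i+1}$ vertices and average degree at least $\sqrt{D_i}$, then Theorem B gives inside it a regular graph $G_{i+1}$ of degree $D_{i+1}\ge D_i^{1/5}$. As $n_3=(\log\log n)^{o(1)}$, this process stops at some $i\le2$.

We thus have a $d$-regular graph, with $d\to\infty$, on at most $N=n_i$ vertices, in which every subgraph on at most $s=\varphi(N)$ vertices is $\sqrt d$-degenerate. Each such subgraph has an orientation with out-degrees at most $\sqrt d$ and in-degrees at most $d$. Its spectral radius is therefore at most $2d^{3/4}$.

Let $P$ be the transition matrix of the simple random walk, and let $\mu$ be a probability vector. Let $U$ and $U'$ carry the $\lfloor s/2\rfloor$ largest entries of $\mu$ and $P\mu$ respectively. Outside these sets, each vector has $\ell^2$-norm at most $\sqrt{2/s}$. The spectral bound on $U\cup U'$ gives
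$$\|P\mu\|_2\le2d^{-1/4}\|\mu\|_2+3/\sqrt s .$$
Hence $P^j(u,v)\le(2d^{-1/4})^j+6/\sqrt s$ for all $u,v,j$.

Keep each edge independently with probability $r/d$, and put $g=(\log\log N)^2$. Given that an edge is kept, the expected number of kept cycles through it of length less than $g$ is at most
$$\sum_{2\le j<g}r^j\big((2d^{-1/4})^j+6/\sqrt s\big)=o(1).$$
The probability that it meets more than $20r$ other kept edges is at most $1/10$. Delete all edges of these two kinds. Some outcome has average degree at least $r/2$, maximum degree at most $21r$ and girth at least $g$. Now apply Theorem A.

**Case 2: at least half of the edges meet vertices of $B$ of degree greater than $\varphi(n)$.**

Put $\xi=1/(2q)$ and $\eta=\xi/(4r)$. Split these vertices of $B$ into at most $\eta^{-1}\log\log n$ classes, each with degrees in an interval $(\Delta^{1-\eta},\Delta]$, where $\Delta\ge\varphi(n)$. Call an edge $ab$ into a class *useful* if $a$ has at least $qr$ neighbours in that class. At most $|A|qr\eta^{-1}\log\log n\le D|A|/4$ edges into the classes are not useful. So for some nonempty class $V$, with parameter $\Delta$, at least half of the edges at $V$ are useful.

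For every $a$ with at least $qr$ neighbours in $V$, make a hyperedge from $qr$ of them, allowing repeated hyperedges. This gives at least $|V|\Delta^{1-\eta}/(2D)=|V|\Delta^{1-\eta-o(1)}$ hyperedges.

*Codegrees.* Call a pair *heavy* if it lies in at least $\Delta^{1-\xi}$ hyperedges. A vertex has at most $qr\Delta^\xi$ heavy partners, and any $q$ vertices lie in fewer than $q$ hyperedges. So only $O(|V|\sqrt\Delta)$ hyperedges contain a vertex together with $q$ of its heavy partners. Delete these, and greedily shrink each remaining hyperedge to $r$ vertices with no heavy pair. A random partition of $V$ then gives an $r$-partite subhypergraph with at least $|V|\Delta^{1-2\eta}$ hyperedges.

*Degrees.* Choose nonempty subsets $U_1,\dots,U_r$ of the parts to maximise $m/\prod_j|U_j|^{1/r}$, where $m$ is the number of hyperedges they span. The numbers $d_j=m/|U_j|$ satisfy $d_j\le\Delta$ and $\prod_j d_j\ge\Delta^{r-\xi/2}$.

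Let $\kappa=(2r)^r$. At most $|U_j|/\kappa$ vertices of $U_j$ have degree above $\kappa d_j$. By maximality, they meet at most $m\kappa^{-1/r}=m/(2r)$ hyperedges. Delete these hyperedges for every $j$. At least $m/2$ remain.

*Sampling.* Independently select each vertex of $U_j$ with probability $p_j=d_j/\Delta$, and each hyperedge with probability
$$p=\frac{r}{\Delta\prod_jp_j}\le r\Delta^{\xi/2-1}.$$
A hyperedge *survives* if it and all its vertices are selected, which has probability $r/\Delta$. Condition on the survival of some hyperedges with union $Y$. Among the other hyperedges, the expected number of survivors is

- at most $\kappa r$, for those meeting $Y$ in exactly one prescribed vertex;
- at most $|Y|^2r\Delta^{-\xi/2}$, for those meeting $Y$ in two or more vertices.

Put $g=(\log\log n)^2$. Suppose that a survivor $e_1$ lies on a cycle of length less than $g$ in the incidence graph of the survivors. Follow the cycle $e_1,e_2,\dots$ up to the first hyperedge that meets the union of its predecessors in two or more vertices. Given that $e_1$ survives, the expected number of such sequences is at most
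$$g(\kappa r^2)^g(rg)^2r\Delta^{-\xi/2}=o(1).$$

Call a survivor *good* if it lies on no such cycle and meets at most $10\kappa r^2$ other survivors. Each survivor is good with conditional probability at least $1/2$. We therefore expect at least $rm/(4\Delta)$ good hyperedges, and exactly $rm/\Delta$ selected vertices. In some outcome the first number exceeds one fifth of the second.

The corresponding incidence graph is a subgraph of the original graph. It has girth at least $g$, average degree at least $r/3$ and maximum degree at most $11\kappa r^2$. Since $\log\log(11\kappa r^2)=O(\log r)$, Theorem A finishes the proof with $N=n$. ∎

## 3. Conventions and tools

From now on, statements concern sequences of graphs with $n\to\infty$, and constants do not depend on $n$. Fix $g=g(n)$ with $g/\log\log n\to\infty$.

A graph is **tame** if it is bipartite and has at most $n$ vertices, bounded maximum degree and girth at least $g$. We write $A,B$ for its sides, $V$ for its vertex set and $\Delta\ge4$ for a constant bound on its degrees.

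A quantity is **polylog** if it is at most $(\log n)^{O(1)}$, **negligible** if it is at most $(\log n)^{-\omega(1)}$, and **short** if it is $O(\log\log n)$. Thus balls of short radius have polylog size, and $2^{-cg}$ is negligible for each constant $c>0$.

A graph has *expansion* $\lambda$ if $|\partial U|\ge\lambda|U|$ whenever $|U|\le|V|/2$. It is **expanding** if this holds with $1/\lambda$ polylog. By Cheeger's inequality, a graph of bounded degree is expanding exactly when the second smallest eigenvalue of its Laplacian $\mathcal L$ is at least $1/\text{polylog}$.

For edge weights $x$, put $x(v)=\sum_{e\ni v}x_e$. For an edge $e=uv$, put $b_e=\mathbf 1_u-\mathbf 1_v$, so that $\mathcal L=\sum_e b_eb_e^T$. We use the following standard results.

- **Gale's theorem** [12]. In a bipartite graph, let $h:V\to\mathbb R$ satisfy $h(A)=h(B)$, and let the edges have capacities $c_e\ge0$. Suppose that $|h(U\cap A)-h(U\cap B)|\le c(\partial U)$ whenever $|U|\le|V|/2$. Then there are edge weights $z$ with $|z_e|\le c_e$ and $z(v)=h(v)$.
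- **Integrality.** In a bipartite graph, edge weights in $[0,1]$ with integer vertex sums can be rounded to $\{0,1\}$, preserving the vertex sums and all weights that are already integers.
- **Local lemma** [2]. Suppose that each bad event depends on at most $m$ of a family of independent variables. If, for each variable, the probabilities of the bad events depending on it sum to at most $1/(4m)$, then all bad events can be avoided.
- **Marcus–Spielman–Srivastava** [16, Corollary 1.5]. If $\sum u_iu_i^T=I$ and $\|u_i\|^2\le\delta$, then the vectors can be partitioned into $m$ classes, each satisfying $\|\sum u_iu_i^T\|\le(m^{-1/2}+\delta^{1/2})^2$.
- **Matrix Hoeffding** [19, Theorem 1.3]. Let $Y_i$ be independent, mean-zero, symmetric matrices of order at most $n$, with $Y_i^2\preceq A_i^2$ for fixed symmetric $A_i$. Put $\sigma^2=\|\sum A_i^2\|$. Then $\Pr(\|\sum Y_i\|\ge s)\le2n\exp(-s^2/(8\sigma^2))$.

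**Lemma 4 (splitting).** Fix $0<\varepsilon\le 1/2$ and an integer $d$ that is large in terms of $\varepsilon$. Let $H$ be tame and expanding, with weights $y_e\in[\varepsilon,1-\varepsilon]$ such that $y(v)=d$ for all $v$. Then $H$ has a $d$-factor $F$ such that both $F$ and $H-E(F)$ are expanding.

*Proof.* The minimum degree is at least $d$. Send a unit flow from a vertex down its breadth-first tree for $\lfloor g/3\rfloor$ levels, dividing it equally among the children at each step. Its energy is at most $\sum_{j\ge1}(d-1)^{-j}=1/(d-2)$, and its final distribution has negligible $\ell^2$-norm. By expansion, any two such distributions are joined by a flow of negligible energy. So all effective resistances are at most $5/d$.

Apply Marcus–Spielman–Srivastava to the vectors $\mathcal L^{-1/2}b_e$ in $\mathbf 1^\perp$, with $m=\lceil8/\varepsilon\rceil$. This partitions $H$ into spanning subgraphs $T_1,\dots,T_m$ with $\mathcal L_{T_i}\preceq(\frac1m+\frac1{2m^2})\mathcal L$. These Laplacians sum to $\mathcal L$, so also $\mathcal L_{T_i}\succeq\mathcal L/(2m)$. Thus each $T_i$ is expanding, and $T_1\cup T_2$ contains at most an $\varepsilon/2$ fraction of every cut.

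Change $y$ to 1 on $T_1$ and to 0 on $T_2$. Gale's theorem, with capacity $\varepsilon$ on all other edges, restores the vertex sums. Integrality gives a $d$-factor containing $T_1$ and avoiding $T_2$. ∎

Taking $y$ constant, we can split a tame regular expanding graph of large degree into two spanning regular expanding graphs whose degrees differ by at most one.

An *ear* of a subgraph $\Gamma$ is a nontrivial path with both ends in $\Gamma$ and with no edge or internal vertex in $\Gamma$. Call $\Gamma$ **$t$-clean** if it has no ear of length at most $t$. Suppose that $\Gamma$ is $t$-clean in a tame graph, where $t\ge3$ is short. Then the vertices within distance $t/3$ of $\Gamma$ induce $\Gamma$ together with disjoint trees hanging from its vertices.

**Lemma 5 (deletion).** Let $K$ be a large constant. Let $H$ be tame with expansion $\lambda\le1$, where $1/\lambda$ is polylog. Suppose that $H$ has weights satisfying
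$$\frac1{500K}\le x_e\le\frac{500}K,\qquad |x(v)-1|\le\frac{\lambda}{8000K}.$$
Let $t$ be short with $2^{t/3}\ge32/\lambda$, and let $\Gamma\subseteq H$ be $t$-clean with maximum degree at most 3. Let $X\subseteq V(\Gamma)$ be such that $H-X$ has sides of equal size. Then $H-X$ is expanding, and it has weights $x'$ with $x_e/2\le x'_e\le3x_e/2$ and $x'(v)=1$ for all $v$.

*Proof.* The minimum degree $\delta$ is at least $K/1000$. Let $U\subseteq V\setminus X$ with $|U|\le|V|/2$, and write $\partial'U$ for its boundary in $H-X$.

A vertex $y\in U$ adjacent to $X$ has at most three neighbours in $X$. It also has at least $\delta-3$ children in the trees hanging from $\Gamma$. The edge to a child, together with the subtree below it, forms a *branch*. Each branch contains an edge of $\partial'U$ or at least $2^{\lfloor t/3\rfloor-2}\ge4/\lambda$ vertices of $U$ below $y$. Each edge or vertex is counted in at most two branches. Hence
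$$e(U,X)\le\frac6{\delta-3}\Big(|\partial'U|+\frac\lambda4|U|\Big).$$
Together with $|\partial'U|+e(U,X)\ge\lambda|U|$, this gives $|\partial'U|\ge\lambda|U|/4$, and then $e(U,X)\le12|\partial'U|/(\delta-3)$.

The total absolute error in the vertex sums of $H-X$ over $U$ is therefore at most
$$\frac{500}Ke(U,X)+\frac{\lambda|U|}{8000K}\le\frac{|\partial'U|}{1000K}.$$
Apply Gale's theorem with capacities $x_e/2$. ∎

**Lemma 6 (mixing).** Let $H$ be an expanding graph of bounded degree with $O(n)$ vertices, and let $c>0$ be constant. There is an even polylog $\ell\ge\log n$ with the following property. If $Q$ is a doubly stochastic matrix with $Q(x,y)+Q(y,x)\ge c$ for all $xy\in E(H)$, then all entries of $((I+Q)/2)^\ell$ lie between $1/(2|V|)$ and $2/|V|$.

*Proof.* The matrix $\bar Q=(I+Q)/2$ preserves $\mathbf 1^\perp$, and
$$\|\bar Qf\|^2\le\|f\|^2-\tfrac12\langle f,(I-Q)f\rangle\le\|f\|^2-\tfrac c4f^T\mathcal L_Hf.$$
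So its norm on $\mathbf 1^\perp$ is at most $1-1/\text{polylog}$. ∎

## 4. An exactly regular expander

**Proposition 7.** For every sufficiently large constant $d$ there is $K$ such that every tame $K$-regular graph $G$ contains a $d$-regular expanding subgraph.

*Proof.* Put $K=1500d$, $\lambda=1/(4\log n)$, $t=\lceil3\log(32/\lambda)\rceil$ and $\eta=\lambda K^{-t-3}$. Note that $1/\eta$ is polylog.

Let $f(x)=x(1-\ln(Kx))$, with $f(0)=0$. Let $\psi$ be the even convex function with $\psi(0)=0$ and $\psi'(s)=10\min(s/\eta,1)$ for $s\ge0$. For $S\subseteq V(G)$, define
$$\Phi(S)=\max_{x:E(G[S])\to[0,\infty)}\Big(\sum_ef(x_e)-\sum_{v\in S}\psi(1-x(v))\Big).$$
Choose a nonempty $S$ maximising
$$\frac{\Phi(S)}{|S|}-\lambda\log|S|.$$
The weights $1/K$ show that $\Phi(V(G))\ge|V(G)|/2$. So $\Phi(S)>0$, which implies $|S|\ge2$. By maximality,
$$\Phi(S-v)<\Phi(S)\quad\text{for every }v\in S.\tag{1}$$

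Let $H=G[S]$, and let $x$ attain $\Phi(S)$. All $x_e$ are positive because $f'(0+)=\infty$. Put $p_v=\psi'(1-x(v))\in[-10,10]$. Differentiating gives
$$x_{uv}=e^{p_u+p_v}/K,\qquad f'(x_{uv})=-p_u-p_v.\tag{2}$$

*Step 1: $H$ has expansion $\lambda$.* Let $0<|U|\le|S|/2$. Restricting $x$ to $U$ and to $S\setminus U$ loses at most $(1+20e^{20})/K\le1$ for each edge of $\partial_HU$. Thus
$$\Phi(S)-|\partial_HU|\le\Phi(U)+\Phi(S\setminus U)\le\Phi(S)-\lambda|U|,$$
where the second inequality follows from the choice of $S$.

*Step 2: $x(v)>1/5$ for every $v$.* Restrict $x$ to $S-v$. The edge terms fall by at most $21x(v)$, and the penalties of the neighbours rise by at most $10x(v)$. The penalty at $v$, which is at least $10(1-x(v))-5\eta$, disappears. The total change is at least $10-41x(v)-5\eta$, so (1) gives the claim. By (2), the minimum degree $\delta$ of $H$ is at least $Ke^{-20}/5$.

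*Step 3: $p_v\le3$ for every $v$.* Suppose that $p_v>3$. Then $x(v)<1$. We delete $v$ and pass the resulting errors down the tree formed by the ball of radius $\lfloor g/3\rfloor$ around $v$ in $H$.

Put $z_e=-x_e$ on the edges at $v$. At every other non-leaf vertex $u$ of the tree, with parent edge $e$, give each child edge the value $-z_e/(\deg u-1)$. Put $z=0$ elsewhere. Then $z(u)=0$ except at $v$ and at the leaves. On the $j$th level of edges, we have $\sum|z_e|=x(v)<1$ and $|z_e|/x_e\le e^{40}(\delta-1)^{1-j}$. In particular, $x+z$ is an admissible weighting for $S-v$.

For the edges at $v$ we have $f(0)-f(x_e)=f'(x_e)z_e-x_e$. For the other edges, $|z_e|\le x_e/2$, so
$$f(x_e+z_e)-f(x_e)\ge f'(x_e)z_e-z_e^2/x_e.$$
At a leaf $u$, the term $-\psi(1-x(u))$ changes by at least $p_uz(u)-5z(u)^2/\eta$. By (2), we have $\sum_ef'(x_e)z_e=-\sum_up_uz(u)$, so the linear terms at the leaves cancel. Therefore
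$$\Phi(S-v)-\Phi(S)\ge(p_v-1)x(v)-\frac{e^{40}}{\delta-2}-\frac5\eta\sum_{u\text{ a leaf}}z(u)^2.$$
The first term exceeds $2/5$, the second is at most $1/5$, and the third is negligible. This contradicts (1).

*Step 4: rounding.* If $p_v<-3$, then (2) and Step 3 give $x(v)<1$, which forces $p_v>0$. So $|p_v|\le3$ for all $v$. It follows that $|x(v)-1|\le\eta$ and $1/(500K)\le x_e\le500/K$.

The sides of $H$ therefore differ in size by at most $\eta|S|$. The larger side contains at least $|S|/(2K^{t+1})\ge\eta|S|$ vertices at pairwise distance greater than $t$. Choose a subset $X$ of these so that $H-X$ has equal sides. Lemma 5, with $\Gamma$ the edgeless graph on $X$, shows that $H-X$ is expanding and gives weights $x'$. The weights $dx'$ lie in $[10^{-7},1/2]$, so Lemma 4 applies. ∎

## 5. Linking

In this section $G$ is tame, and $H$ is a spanning regular expanding subgraph of degree at least 2. Let $F$ be a spanning subgraph of $G-E(H)$ with maximum degree at most 2. A **defect** is a vertex of degree less than 2 in $F$.

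Orient $H$ from $A$ to $B$, and $F$ from $B$ to $A$. Directed walks then alternate between $H$ and $F$, and never backtrack. In a walk of length $m$, the **depth** of position $j$ is $\min(j,m-j)$.

Take $\ell$ from Lemma 6 with $c=1/\Delta$. It does not depend on $F$. Given polylog numbers $q,q'\ge1$, define the short radii
$$R=\lceil\log(\ell^4q^2)\rceil,\qquad R'=R+\lceil\log q'\rceil.\tag{3}$$

**Lemma 8.** Let $(u_i,v_i)$ be pairs of vertices, let $Y\subseteq V$, and let $\sim$ be a symmetric relation on $V$. Suppose that:

1. each vertex is related to at most $q$ vertices;
2. each ball of radius $R$ contains at most $q$ of the $u_i$ and $v_i$, counted with multiplicity;
3. $Y$ contains all defects and has at most $q'$ vertices in each ball of radius $R'$;
4. no directed walk of length at most $R'$ that starts at some $u_i$ or ends at some $v_i$ visits a defect.

Then there are directed walks $W_i$ from $u_i$ to $v_i$, with lengths in $[3\ell,4\ell]$, such that:

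- **(a)** no position of depth greater than $R'$ is in $Y$;
- **(b)** any two related positions, both of depth greater than $R$, lie on the same walk and are at most $R$ steps apart.

*Proof.* Since $|A|=|B|$, we can add *fake* edges between defects to make $F$ a 2-regular bipartite multigraph. Orient them from $B$ to $A$. The transition matrix $Q$ of the resulting directed random walk is doubly stochastic.

The central binomial coefficient gives $((I+Q)/2)^\ell\ge Q^{\ell/2}/(\ell+1)$ entrywise. So by Lemma 6, all entries of $Q^j$ are at most $2(\ell+1)/|V|$ for $j\ge\ell$. Considering $Q^{3\ell}((I+Q)/2)^\ell$, we also find $m_i\in[3\ell,4\ell]$ with $Q^{m_i}(u_i,v_i)\ge1/(2|V|)$.

Let $W_i$ be the random walk of length $m_i$ from $u_i$, conditioned to end at $v_i$. Choose these walks independently. We use two observations.

*Domination.* Consider an initial part and a final part of $W_i$ that are separated by at least $\ell$ steps. Their joint law is at most $4(\ell+1)$ times the law of a free forward walk from $u_i$ and an independent free backward walk from $v_i$. Any two positions can be covered by such parts, as $m_i\ge3\ell$.

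*Spreading.* For $j<g/2$, a free forward or backward walk reaches a specified vertex in exactly $j$ steps, using no fake edge, with probability at most $2^{-j}$. This is because there is at most one route.

Suppose that $W_i$ violates (a) in its first half, and let $j$ be the first offending position. By assumptions 3 and 4, no fake edge occurs before $j$. Conditioning on the first $j-R'$ steps bounds the corresponding probability for a free walk by $q'2^{-R'}$. The second half is symmetric. So $W_i$ violates (a) with probability $O(\ell^2q'2^{-R'})=o(1)$. A walk satisfying (a) uses no fake edge.

Next, fix two positions of $W_i$ that have depth greater than $R$ and are more than $R$ steps apart. In the dominating free walks, we can expose one of these positions before the last $R$ steps leading to the other. So the probability that $W_i$ satisfies (a) but violates (b) on its own is $O(\ell^3q2^{-R})=o(1)$. Condition each $W_i$ on having neither violation. This at most doubles all probabilities concerning $W_i$.

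Finally, assumptions 2 and 4 give $\sum_iQ^R(u_i,y)\le q2^{-R}$ for every $y$. By double stochasticity the same bound holds at all later times, and it also holds for backward walks. Hence the expected number of walks visiting a given vertex at depth greater than $R$ is $O(\ell^2q2^{-R})$.

Only $O(\ell q)$ vertices are related to a vertex of $W_i$. So, for fixed $i$, the probabilities that $W_i$ and $W_{i'}$ together violate (b) sum over $i'\ne i$ to $O(\ell^3q^22^{-R})=o(1)$. The local lemma completes the proof. ∎

**Lemma 9.** Suppose that $F$ is a 2-factor. For every short $t$ there is a short $t'$ with the following property. Let $\Gamma\subseteq G$ be $t'$-clean with maximum degree at most 2. Let $(u_i,v_i)$ be pairs of vertices of $\Gamma$, with all these vertices distinct. Suppose that each $u_i$ has an out-edge outside $\Gamma$ and each $v_i$ has an in-edge outside $\Gamma$.

Then there are disjoint directed paths from $u_i$ to $v_i$, each of length at least $\ell$ and internally disjoint from $\Gamma$, whose union with $\Gamma$ is $t$-clean.

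*Proof.* Let $x\sim y$ mean that $\operatorname{dist}(x,y)\le t$, and put $q=\Delta^{t+1}\log n$. This determines $R$. Let $Y$ be the set of vertices within distance $R+t+1$ of $\Gamma$, and put $q'=\Delta^{R+t+2}\log n$. This determines $R'$. Set $t'=10R'$.

By cleanness, a ball of radius $2R'$ contains $O(R')=o(\log n)$ vertices of $\Gamma$. So Lemma 8 applies to the other ends of the given out-edges and in-edges. Extend the resulting walks by these edges.

The parts of depth at most $R'$ descend into distinct trees hanging from $\Gamma$. They are therefore disjoint paths, and their union with $\Gamma$ is $t$-clean.

Now let $x$ be a position of depth greater than $R'$. By (a), it is at distance greater than $t$ from $\Gamma$ and from all positions of depth at most $R$. By (b), every position within distance $t$ of $x$ is then at most $R$ steps away on the same walk. By the girth condition, that section of the walk is the only short path between its ends. So $x$ creates neither a repeated vertex nor an ear of length at most $t$. ∎

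## 6. Almost covering by cycles through marked edges

The first lemma lets us construct expanding subgraphs of degree four.

**Lemma 10.** Let $J$ and $H$ be edge-disjoint subgraphs of a tame graph. Suppose that $J$ is cubic, $V(H)\subseteq V(J)$, and $J\cup H$ is expanding. For every short $t$ there is a matching $M\subseteq H$, which is $t$-clean in $H$, such that $J\cup M$ is expanding.

*Proof.* Select each edge of $H$ independently with probability $p=\Delta^{-t-2}$. Let $M$ consist of the selected edges with no other selected edge within distance $t$ in $H$. Each edge lies in $M$ with probability at least $p/2$. So $\mathcal L_J+\mathbb E\mathcal L_M\succeq\mu I$ on $\mathbf 1^\perp$, for some $\mu\le 1$ with $1/\mu$ polylog. Put $E=\mathcal L_M-\mathbb E\mathcal L_M$, and note that $\|E\|\le2\Delta$.

Let $\Pi$ be the projection onto the eigenspaces of $\mathcal L_J$ with eigenvalue at most $1/10$. Counting closed walks of length $2j<g$ in the cubic tree gives $2.9^{2j}\Pi_{vv}\le(2\sqrt2)^{2j}$. Thus $\eta=\max_v\Pi_{vv}$ is negligible.

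Partition $E(H)$ into polylog many classes, each consisting of edges at pairwise distance greater than $2t+2$. Within a class, the events $e\in M$ are independent. Moreover,
$$\sum_e(\Pi b_eb_e^T\Pi)^2\preceq8\eta\Delta I.$$
Apply matrix Hoeffding to each class with $s=\eta^{1/4}$. This gives an outcome in which $\|\Pi E\Pi\|$ is negligible.

Let $f\perp\mathbf 1$ be a unit vector, and let $c>0$ be a small constant. If $f^T\mathcal L_Jf\le c\mu^2$, then $\|f-\Pi f\|^2\le10c\mu^2$. Hence $|f^TEf|\le\mu/2$, and so $f^T(\mathcal L_J+\mathcal L_M)f\ge\mu/2$. In all cases $f^T(\mathcal L_J+\mathcal L_M)f\ge c\mu^2$. ∎

Given $F\subseteq G$ and integers $L,\rho$, let $\Omega(v)$ be the set of vertices that can be reached from $v$ by following, in order,

- a path of length at most $\rho$ in $G$;
- a path of length at most $L$ in $F$;
- a path of length at most $\rho$ in $G$.

**Lemma 11.** Let $G$ be tame, and let $T$ be a spanning 4-regular expanding subgraph in which at least $|V|/\text{polylog}$ edges are *marked*. There is a polylog $L$ such that, for every short $\rho$, some spanning subgraph $F\subseteq T$ of maximum degree at most 2 satisfies:

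- **(F1)** every path of length $L$ in $F$ contains a marked edge;
- **(F2)** for every $v$, the graph $G[\Omega(v)]$ is a tree containing at most 500 defects of $F$.

*Proof.* **The choice of $L$.** The non-backtracking walk on the directed edges of $T$ is doubly stochastic. We check that its undirected transition graph is expanding.

The transitions through a vertex of $T$ form a connected graph on the eight directed edges at that vertex. Suppose that $b$ transitions cross the boundary of a set $\Sigma$ of directed edges. Then all but at most $b$ vertices have either all eight or none of their directed edges in $\Sigma$. No edge joins vertices of these two kinds. Since $T$ is expanding, $\Sigma$ or its complement has size at most $b\cdot\text{polylog}$.

By Lemma 6, from any start the walk meets a marked edge within polylog many steps with probability at least $1/\text{polylog}$. So there is an even polylog $L$ such that, from any start, its first $L/2$ edges are all unmarked with probability at most $1/n$.

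**The random construction.** Put
$$W=5L\Delta^{2\rho+4}\log n,\qquad\Lambda=W^4.$$
Give each vertex $x$ an independent variable with the following independent parts:

- a uniformly random partition $\alpha_x$ of its four $T$-edges into two pairs;
- a label placing $x$ in a set $Z$ with probability $W^{-2}$;
- if $x\in A$, a fair bit for each $T$-edge at $x$.

Joining paired edges at the vertices outside $Z$ decomposes $T$ into trails, which we call *segments*. Since $T$ is bipartite, every segment has exactly two alternating red–blue colourings. Choose between them using the bit of its first edge in a fixed ordering of $E(T)$.

Each $x\notin Z$ has two red and two blue edges. Let $\beta_x$ be this pairing by colour. Let $F$ consist of the red edges not meeting $Z$. Every defect is in $Z$ or is a $T$-neighbour of $Z$.

A *$G$-link* is a path of length at most $\rho+1$ in $G$. An *$\alpha$-link* is a walk of length at most $\Lambda$ in $T$ that has no internal vertex in $Z$ and follows the pairings $\alpha$. A *$\beta$-link* is defined in the same way using $\beta$, with length at most $L$. Let $\mathcal N_j(v)$ be the set of vertices reachable from $v$ by at most $j$ links. Links are reversible, and $|\mathcal N_j(v)|\le(6\Lambda)^j$.

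**Reduction to a local estimate.** The *test at $v$* explores $\Omega(v)\subseteq\mathcal N_3(v)$. At each vertex of this set, it finds the colours of the incident edges by following their segments. It stops and fails if it follows an $\alpha$-link of length $\Lambda$. Otherwise, it fails if (F2) is false at $v$ or if (F1) is false for a path starting at $v$. The test reads only variables in $\mathcal N_4(v)$, and so at most $m=(6\Lambda)^4$ of them.

Our bad events are the possible transcripts of failing tests. For a vertex $w$, the sum of the probabilities of the transcripts involving $w$ equals the expected number of tests that read $w$ and fail. Such a test is based at a vertex of $\mathcal N_4(w)$. The sum is therefore at most $m\Pr(\mathcal B_w)$, where $\mathcal B_w$ is the event that one of the following occurs:

1. an $\alpha$-link of length $\Lambda$ starts in $\mathcal N_7(w)$;
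2. for some $v\in\mathcal N_4(w)$, more than 100 vertices of $Z$ are reachable from $v$ by a $G$-link, a $\beta$-link and a $G$-link, in this order;
3. $\mathcal N_7(w)$ contains a $\beta$-link of length $L$ with no marked edge;
4. $G[\mathcal N_7(w)]$ contains a cycle.

We will show that
$$\Pr(\mathcal B_w)\le m\Lambda^{-25}+\text{negligible}.\tag{4}$$
Then $m^2\Pr(\mathcal B_w)=o(1)$, and the local lemma gives an outcome in which no test fails.

**Passing to the universal cover.** Root the universal covering tree of $G$ at a lift of $w$. Run the same construction on the lift of $T$, with independent variables at all vertices. Pull back the marks and the edge ordering, breaking ties in a fixed way.

In this tree, form an auxiliary graph whose nodes are the segments, where each $x\notin Z$ gives an edge joining the two segments through $x$. This graph is a forest, and the segments are coloured independently. So, given $Z$ and $\alpha$, the pairings $\beta_x$ for $x\notin Z$ are independent and uniform among the two pairings other than $\alpha_x$.

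Define $\beta_x$ with this same distribution for $x\in Z$, using fresh randomness. Now the pairs $(\alpha_x,\beta_x)$ are independent of each other and of $Z$, and each of $\alpha_x$ and $\beta_x$ is uniform.

In the tree, enlarge the class of links by allowing them to pass through $Z$. Let $\widehat{\mathcal N}_j$ be the resulting sets around the root. The bound $(6\Lambda)^j$ on their size still holds. Cancelling backtracking shows that $y\in\widehat{\mathcal N}_j$ exactly when the path from the root to $y$ is a concatenation of at most $j$ links. This event depends only on the pairings at the internal vertices of that path.

In $G$, we can decide $\mathcal B_w$ by exploring from $w$ and stopping if event 1 is found. This reads only variables in $\mathcal N_8(w)$. Couple this exploration with the one in the tree until two vertices that are read have the same image in $G$. If the covering map is injective on $\widehat{\mathcal N}_8$, then the coupling never breaks and the exploration finds no cycle. So it suffices to bound, in the tree, the probabilities of events 1–3 and of non-injectivity.

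**Events 1 and 2.** Since $Z$ is independent of the pairings, event 1 has probability at most $4(6\Lambda)^7(1-W^{-2})^{\Lambda-1}$, which is negligible. In event 2, at most $W$ vertices are reachable from each $v$. Its probability is thus at most $m(W\cdot W^{-2})^{100}=m\Lambda^{-25}$.

**Event 3.** A path of length $L$ contains a subpath of length $L/2$ leading away from the root. Let $xx'$ be the first edge of this subpath. Conditional on $x'\in\widehat{\mathcal N}_7$, following $\beta$ onwards from $xx'$ projects to a non-backtracking random walk in $T$. By the choice of $L$, event 3 has probability at most $(6\Lambda)^7/n$.

**Non-injectivity.** Suppose that distinct $y,y'\in\widehat{\mathcal N}_8$ have the same image. Their distance is at least $g$. So one of them, say $y$, is at distance at least $g/2$ from their last common ancestor. Let $x$ be the ancestor of $y$ at distance $h=\lfloor g/3\rfloor$. Then $x\in\widehat{\mathcal N}_8$, and $x$ is not on the path from the root to $y'$.

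By the girth condition, $x$ and $y'$ determine $y$. The path from $x$ to $y$ must be a concatenation of at most eight links. This event is independent of the event $x,y'\in\widehat{\mathcal N}_8$. Choosing the types and ends of the links bounds its probability by
$$(3h+3)^8\,3^{-(h-1-8(\rho+2))},$$
which is negligible. The expected number of pairs $x,y'\in\widehat{\mathcal N}_8$ is polylog, so non-injectivity has negligible probability. This proves (4). ∎

## 7. Hamiltonicity and the main theorem

**Proposition 12.** For every sufficiently large constant $d$, every tame $d$-regular expanding graph $G$ is Hamiltonian.

*Proof.* By Lemma 4, split $G$ into spanning regular expanding graphs $G_1,G_2,G_3$, each of degree at least $d/5$. Choose a short $t$ large enough for Lemma 5 in each $G_i$.

**Step 1: the absorber.** We apply Lemma 9 twice, with $H=G_1$ and with $F$ a 2-factor of $G_2$. Let $t'$ be the value it gives for $t$, and let $t''$ be the value it gives for $t'$.

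Take a maximal set $M_0$ of edges of $G_1$ at pairwise distance greater than $t''$ in $G$, and mark these edges. There are at least $|V|/\text{polylog}$ of them. The first application of Lemma 9 extends them to disjoint directed cycles whose union is $t'$-clean.

Write the cycle through a marked edge $ab$ as $a,b,p_1,\dots,p_{2m}$. In the second application, join $p_j$ to $p_{2m+2-j}$ by a path, called a *rung*, for each $2\le j\le m$. At the same time, arrange the cycles in a cyclic order, and join the vertex $p_{m+1}$ of each cycle to the vertex $p_1$ of the next. The resulting graph $\Gamma$ is $t$-clean and has maximum degree 3. Put $X=V(\Gamma)\setminus V(M_0)$.

The edges $p_1p_2,p_3p_4,\dots,p_{2m-1}p_{2m}$ and the rungs form a single zigzag path from $p_1$ to $p_{m+1}$. Joining these zigzags gives a cycle with vertex set $X$. In particular, $X$ has equally many vertices on both sides.

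By reflection, the pairs $p_2p_3,\dots,p_{2m-2}p_{2m-1},p_{2m}p_1$ and the rungs also form a zigzag from $p_1$ to $p_{m+1}$. Given a cycle of $G-X$ through $ab$, we can replace the pair $p_{2m}p_1$ by the path that goes from $p_{2m}$ to $a$, around that cycle to $b$, and then to $p_1$. These replacements can be made simultaneously for disjoint cycles. Thus:

> It suffices to find a 2-factor of $G'=G-X$ in which every cycle contains a marked edge.

**Step 2: two expanding subgraphs of $G'$.** Apply Lemma 5, starting from constant weights, to obtain the graphs $G_1'=G_1-V(\Gamma)$, $G_2-X$ and $G_3-X$. Each is expanding and has weights with vertex sums 1 that are within a factor 2 of the original weights.

By integrality, $G_2-X$ has a 3-factor $J$. Multiply the weights of $G_3-X$ by $\lfloor\deg(G_3)/3\rfloor$, so that they lie in $[1/7,1/2]$. Lemma 4 then gives a spanning regular expanding subgraph $H\subseteq G_3-X$ of degree at least 1000.

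Every vertex of $V(M_0)$ has a $J$-neighbour in $G_1'$, so $J\cup G_1'$ is expanding. Lemma 10 gives a matching $M_1\subseteq G_1'$ such that $J\cup M_1$ is expanding and $M_1$ is clean enough to apply Lemma 5 in $G_1'$. That lemma and integrality give a perfect matching $M_2$ of $G_1'-V(M_1)$. Then
$$T=J\cup M_0\cup M_1\cup M_2$$
is a spanning 4-regular expanding subgraph of $G'$. It contains all marked edges and is edge-disjoint from $H$.

**Step 3: alternating walks between defects.** From now on we work in $G'$. Take $L$ from Lemma 11 for $T$, and take $\ell$ as in Section 5 for $H$. Put $q=2L+1000$ and $q'=500\Delta^{R+2}q$, where $R$ and $R'$ are given by (3). Let $F$ be given by Lemma 11 with $\rho=R'+1$.

Write $x\sim y$ if $\operatorname{dist}_F(x,y)\le L$. Let $Y$ be the set of vertices related to some vertex within distance $R+1$ of a defect. If a vertex of $Y$ is within distance $R'$ of $v$, then the corresponding defect lies in $\Omega(v)$. So by (F2), each ball of radius $R'$ contains at most $q'$ vertices of $Y$.

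For each defect $u$, choose $2-\deg_F(u)$ distinct edges $uu'\in H$ such that the component of $G'[\Omega(u)]-u$ containing $u'$ has no defect. This is possible by (F2), since $H$ has degree at least 1000. The total deficiency is the same on both sides. Pair the edges $uu'$ chosen for defects $u\in A$ with the edges $vv'$ chosen for defects $v\in B$.

The pairs $(u',v')$ satisfy the assumptions of Lemma 8. Indeed, assumption 2 follows from (F2), and assumption 4 follows from the choice of these edges. Apply the lemma, and extend each walk by its edges $uu'$ and $v'v$. Call the positions of the unextended walks *interior*, and keep their original depths.

*Claim. If an interior position $x$ is related to a position $y$ of an extended walk, then they lie on the same extended walk, at most $R'$ steps apart.*

Suppose first that one of the two positions has depth greater than $R'$. By (a), it lies outside $Y$. The other is then at distance greater than $R+1$ from all defects, so it is interior and has depth greater than $R$. Now (b) applies.

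Otherwise, $x$ lies on an end section of length $\rho$ that starts with a chosen edge $uu'$. Similarly, $y$ lies on an end section that starts at a defect $w$. The part of the first section from $u$ to $x$, the $F$-path from $x$ to $y$, and the part of the second section from $y$ to $w$ all lie in the tree $G'[\Omega(u)]$.

The $F$-path cannot use the edge $u'u\in H$. So $y$ lies in the defect-free component containing $u'$, and the part from $y$ to $w$ must leave that component through $u'u$. An end section contains no defect except its first vertex. Hence $w=u$, and the two sections have the same first edge. They are therefore the same section, which proves the claim.

**Step 4: the 2-factor.** By the claim and the girth condition, all interior positions are distinct vertices, and none is a defect. So the extended walks are internally disjoint alternating paths. Add their $H$-edges to $F$ and delete their $F$-edges. The result is a 2-factor $F^*$ of $G'$.

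Let $C$ be a cycle of $F^*$. If $C\subseteq F$, then $C$ has length greater than $L$ by (F2), and it contains a marked edge by (F1).

Otherwise, $C$ contains an interior vertex $x$ of an alternating path. Leave $x$ by its remaining $F$-edge, and follow $F$ to the first vertex $y\ne x$ on an alternating path. Such a vertex exists, because both the other $F$-neighbour of $x$ and all defects lie on alternating paths. The $F$-path $P$ from $x$ to $y$ is contained in $C$.

If $P$ had length less than $L$, the claim would give a section of an alternating path, of length at most $R'$, joining $x$ to $y$. Together with $P$, this would form a cycle in $G'[\Omega(x)]$, contrary to (F2). So $P$ has length at least $L$, and by (F1) it contains a marked edge. Step 1 now gives a Hamilton cycle. ∎

**Proof of Theorem 2.** If no $C$ worked for some large $d$ and some $a$, counterexamples with $C\to\infty$ would form a sequence of tame $d$-regular expanding graphs. This contradicts Proposition 12. ∎

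**Proof of Theorem 1.** The lower bound follows from [18]. For the upper bound, fix $d$ large enough for Propositions 7 and 12 and for Lemma 4 with $\varepsilon=1/2$. Take $K$ from Proposition 7 for degree $2^kd$, and take $C$ from Proposition 3 with $q=2k$.

Suppose that, for arbitrarily large $n$, some $n$-vertex graph of average degree at least $C\log\log n$ has no $k$ edge-disjoint cycles on the same vertex set. These graphs are $K_{2k,2k}$-free, since $K_{2k,2k}$ decomposes into $k$ Hamilton cycles. Proposition 3 gives a sequence of $K$-regular subgraphs that is tame with respect to the parameter $N\to\infty$.

By Proposition 7, these subgraphs eventually contain a $2^kd$-regular expanding subgraph. Repeated use of Lemma 4 splits it into $2^k$ edge-disjoint spanning $d$-regular expanding subgraphs. By Proposition 12, each of them has a Hamilton cycle. These cycles are pairwise edge-disjoint and have the same vertex set, a contradiction. ∎
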